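\documentclass{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\def\Ga{\Gamma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\M}{\mathcal M}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fz}{\mathfrak z}
\newcommand{\ws}{\mathsf w}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\rt}{\mathrm{rt}}
\newcommand{\ra}{\rightarrow}

\begin{document}

\title[Large torsion primes for mapping class groups]{Exponentially large
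torsion primes in the cohomology of mapping class groups with symplectic
coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Farrell cohomology of the mapping class group of genus $g$ involves
only primes $p\leqslant 2g+1$. We show that ordinary cohomology with
symplectic coefficients involves exponentially larger ones. We first
realize mod $p$ weight systems on Jacobi diagrams by logarithmic forms on
moduli spaces of curves. We then construct a combination of diagrams of
genus $O(\log p)$ which has order $p$. As an application, we find
constants $c,C>0$ such that every prime between $Cg$ and $2^{cg}$ is the
order of a cohomology class of the mapping class group with coefficients
in a tensor power, of degree at most $Cg$, of the first homology of the
surface. All these primes also occur in the integral cohomology of fibre
powers of the universal curve and of moduli spaces of curves with rational
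tails.
\end{abstract}

\maketitle

\section{Introduction}

Let $S_g$ be a closed oriented surface of genus $g\geqslant 2$. We write
$\Ga_g$ for its mapping class group and $P\Ga_g^m$ for the pure mapping
class group with $m$ punctures. Filling in a puncture gives the Birman
exact sequence
$$1\ra\pi_1(S_g)\ra P\Ga_g^1\ra\Ga_g\ra 1.$$
Let $\Pi_g^n$ be the fibre product of $n$ copies of $P\Ga_g^1$ over
$\Ga_g$. It is the quotient of $P\Ga_g^n$ in which the punctures may pass
through one another, and it fits into an exact sequence
$$1\ra\pi_1(S_g)^n\ra\Pi_g^n\ra\Ga_g\ra 1.$$
Its cohomology is assembled from the groups $H^*(\Ga_g,H^{\otimes j})$ with
$j\leqslant n$, where $H=H_1(S_g,\Z)$. Geometrically, the moduli stack
$\M_g$ of smooth curves is a classifying space for $\Ga_g$, and the
$n$-th fibre power $\mathcal C_g^n$ of its universal curve is one for
$\Pi_g^n$. Blowing up the diagonals of $\mathcal C_g^n$ produces the moduli
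stack $\M_{g,n}^{\rt}$ of pointed curves with rational tails.

Torsion in these groups has mainly been studied in two ranges of degrees.
Above the virtual cohomological dimension, which is $4g-5$ for $\Ga_g$
\cite{Ha}, cohomology agrees with Farrell cohomology and is governed by
the finite subgroups \cite[Chapter X]{Br}. Whatever the coefficients, only
primes $p\leqslant 2g+1$ occur there. Finite subgroups were used in this
way by Glover and Mislin \cite{GM}, by Glover, Mislin and Xia \cite{GMX}
and by Lu \cite{Lu}. Chen, Glover and Jensen \cite{CGJ} computed the
$p$-primary Farrell cohomology of several infinite families of pure
mapping class groups; for recent work in this direction see \cite{HP}. In
low degrees the cohomology is stable, and it is described by Madsen and
Weiss \cite{MW}, Galatius \cite{Ga}, Looijenga \cite{Lo} and Kawazumi
\cite{Ka}. There $p$-torsion appears only from degree about $2p$ on, so
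the primes are again small. This leaves the question of which primes occur
between the two ranges. We know of no earlier result which produces
torsion primes growing faster than linearly in $g+n$.

In this paper we show that they grow exponentially.
Theorem~\ref{main} states that there is a constant $C$ such that, for all
$n\geqslant Cg$ and \emph{every} prime $p$ with
$$Cg<p\leqslant 2^{g/10^4},$$
each of the groups
$$H^*(\Ga_g,H^{\otimes n}\oplus H^{\otimes(n+1)}),\qquad
H^*(\Pi_g^n,\Z),\qquad H^*(\M_{g,n}^{\rt},\Z)$$
contains an element of order $p$. Corollary~\ref{pure} carries the first
statement over to pure mapping class groups, including torsion free ones.
Corollary~\ref{exponent} shows that the exponent of the torsion is at
least doubly exponential in $g$. We have not tried to optimize the
constants. We do not decide whether such primes occur in $H^*(\Ga_g,\Z)$
itself.

The torsion comes from a differential form in characteristic $p$ which
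does not lift to characteristic zero. A logarithmic form has a value at
each of certain nodal curves, and the residue theorem imposes linear
relations on these values. We arrange for the relations to compute the
binary expansion of $p$. The passage from moduli spaces to graphs follows
Getzler and Kapranov \cite{GK} and Chan, Galatius and Payne \cite{CGP}, and
graphs with vertices decorated by cusp forms appear in the work of Payne
and Willwacher \cite{PW}. These papers work in characteristic zero. Our
use of Lie algebras to evaluate graphs comes from the theory of Vassiliev
invariants \cite{BN}. The result is an analogue of Williamson's torsion
explosion for Schubert varieties \cite{Wi}, although the proofs are
unrelated.

The paper has the following plan. Section 2 collects facts about
differential forms on moduli spaces. In Section 3 we construct forms with
prescribed values on Jacobi diagrams. In Section 4 we prove an identity
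for invariant forms on Lie algebras, and in Section 5 we use it to build a
combination of diagrams of order $p$. The last section contains the
results on mapping class groups.

\section{Differential forms on moduli spaces of stable curves}

Throughout, $p$ is an odd prime, $\F$ is an algebraic closure of $\F_p$
and $W$ is its ring of Witt vectors. On the stack $\Mb_{h,n}$ of stable
curves we write $D$ for the boundary, $K$ for the canonical bundle, $E$
for the Hodge bundle and $\lambda$ for $\det E$. The universal curve is
$\rho:\Mb_{h,n+1}\ra\Mb_{h,n}$, and $\omega_{\log}$ is its dualizing sheaf
twisted by the marked points.

For $h\geqslant 1$ let $\pi:\Mb_{h,n}\ra\cB$ be the forgetful map, where
$\cB=\Mb_h$ if $h\geqslant 2$ and $\cB=\Mb_{1,1}$ if $h=1$. Then
$D=\Delta+D_{\rt}$, where $\Delta=\pi^*D$ and $D_{\rt}$ is the union of
the divisors of rational tails. The complement of $\Delta$ is
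$\M_{h,n}^{\rt}$. The map $\pi$ is a composite of universal curves, and
$R\rho_*\omega_\rho=E\oplus\cO[-1]$ whenever $\rho$ has a section. Hence
the sheaves $R^i\pi_*K$ are locally free and commute with base change, and
\begin{equation}\label{push}
\pi_*K=K\otimes E^{\otimes n}\qquad(h\geqslant 2).
\end{equation}

Let $N\geqslant 13$ be an odd integer, to be fixed in Section 3. We shall
use the line bundle
$$\cL=\cL_{h,n}=\det R\rho_*(\omega_{\log}^{2})\otimes
(\det R\rho_*\cO)^{-1}\otimes\lambda^{N+1}.$$
It has the following properties over $\Z$.

\begin{itemize}
\item[(L1)] One has $\cL\cong K(D)\otimes\lambda^N$, with the action of the
symmetric group $\Sigma_n$ twisted by the sign character. Indeed, the
quadratic residues at the marked points map $\rho_*(\omega_{\log}^2)$ onto
$\cO^n$ with kernel $\Omega^1(\log D)$, and $\det R\rho_*\cO=\lambda$. In
particular $\cL_{0,3}$ is the sign representation. We fix a generator of
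it, so that a cyclic order of three points determines a trivialization.

\item[(L2)] For every stable graph, the pullback of $\cL$ under the gluing
map is canonically the external tensor product of the bundles $\cL$ of the
vertices. These isomorphisms are compatible with isomorphisms of graphs
and with gluing in stages. To see this, apply the determinant of
cohomology \cite{KM} to the normalization sequences of $\omega_{\log}^2$
and $\cO$. The two sheaves have canonically the same fibres at the nodes,
so the contributions of the nodes cancel. No signs arise, because
$\chi(\omega_{\log}^2)-\chi(\cO)$ and $N+1$ are even.

\item[(L3)] By (L1) there is a $\Sigma_n$-equivariant isomorphism
$\cL_{h,n+1}\cong\rho^*\cL_{h,n}\otimes\omega_{\log}$. The restriction of
$\cL_{h,n+1}$ to the $j$-th section of $\rho$ is thus identified with
$\cL_{h,n}$ in two ways: by the residue, and by (L2) with the cyclic order
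(node, $n+1$, $j$) on the rational tail. The two differ by a unit on
$\Mb_{h,n}$ over $\Z$, that is, by a sign. By equivariance this sign does
not depend on $j$.
\end{itemize}

We need two theorems on de Rham cohomology in characteristic $p$. The
first is due to Deligne and Illusie \cite[4.2]{DI}. The second is due to
Faltings \cite[Theorem 5.3]{Fa} and also follows from the work of Breuil
\cite{Bre} and Tsuji \cite{Ts}; see \cite[Proposition 6.1]{Ro}.

\begin{thm}\label{hodge}
Let $Y$ be a smooth projective $W$-scheme of relative dimension
$d\leqslant p-2$ and let $\Delta_Y$ be a relative normal crossings
divisor.
\begin{itemize}
\item[(1)] The Hodge spectral sequence of
$\Omega^\bullet_{Y_\F}(\log\Delta_Y)$ degenerates at $E_1$.
\item[(2)] For $i\leqslant d$, the $i$-th \'etale cohomology group with
coefficients in $\F_p$ of the geometric generic fibre of $Y-\Delta_Y$ is
obtained from $\mathbb H^i(\Omega^\bullet_{Y_\F}(\log\Delta_Y))$ by the
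exact, dimension preserving functor of Fontaine and Laffaille. This is
natural for automorphisms of $(Y,\Delta_Y)$.
\end{itemize}
\end{thm}

The next lemma allows us to apply these results to moduli stacks; compare
\cite{BP}.

\begin{lem}\label{cover}
Let $h\geqslant 1$ and $p>3(h+n)$. There are a smooth projective
$W$-scheme $Y$ and a finite morphism $Y\ra\Mb_{h,n}$ which is a Galois
\'etale cover over $\M_{h,n}$, with group $G$ of order prime to $p$.
\'Etale locally it is obtained by extracting roots, of orders prime to
$p$, of the equations of the branches of $D$.
\end{lem}

\begin{proof}
Suppose first that $n=0$. Choose an odd prime $q$ which is a primitive
root modulo $p$. Pikaart and de Jong \cite[Section 3.1]{PJ} prove that the
compactified moduli scheme of curves with level structure given by the
largest quotient of $\pi_1(S_h)$ of class $2$ and exponent $q$ is smooth
and projective over $\Z[1/q]$. Let $Y$ be a connected component of it over
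$W$. Its Galois group is an extension of a subgroup of
${\rm Sp}_{2h}(\F_q)$ by a $q$-group. This has order prime to $p$, since
$p\nmid q^{2i}-1$ for $1\leqslant i\leqslant h$. The local description
follows from Abhyankar's lemma and the smoothness of $Y$.

If $n>0$, map $\Mb_{h,n}$ to $\Mb_{h+n}$ by attaching a fixed elliptic
curve at each marked point. Pull back the cover just constructed and take
a connected component of the reduced scheme. The local description shows
that it is smooth and of the required form, and its Galois group is a
subquotient of the previous one.
\end{proof}

In particular, all automorphism groups of points of $\Mb_{h,n}$ have order
prime to $p$. If $\Delta_Y$ is the reduced preimage of $\Delta$, the local
description shows that the $G$-invariant part of the direct image of
$\Omega^i_Y(\log\Delta_Y)$ is $\Omega^i(\log\Delta)$.

\begin{lem}\label{betti}
Let $g\geqslant 2$, $p>3(g+n)$ and $d=3g-3+n$. Suppose that some section
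of $K(\Delta)$ on $\Mb_{g,n}$ over $\F$ does not lift to $W$. Then
$H^i(\M_{g,n}^{\rt},\Z)$ has an element of order $p$ for $i=d$ or $i=d+1$.
\end{lem}

\begin{proof}
Apply Theorem~\ref{hodge} to the cover $Y$ and take $G$-invariants. This
gives
$$\dim H^d(\M_{g,n}^{\rt},\F_p)=
\sum_{i+j=d}\dim H^j(\Mb_{g,n,\F},\Omega^i(\log\Delta)).$$
The same sum in characteristic zero is $\dim H^d(\M_{g,n}^{\rt},\Q)$. By
semicontinuity no term is smaller over $\F$ than in characteristic zero,
and by hypothesis the term with $i=d$ is larger. The universal coefficient
theorem finishes the proof.
\end{proof}

Whenever $(h,n-1)$ is stable, forgetting the $i$-th point defines a trace
map
$${\rm tr}_i:H^1(\Mb_{h,n},K\otimes\lambda^N)\ra
H^0(\Mb_{h,n-1},K\otimes\lambda^N).$$
The proof of the following lemma is the argument of Esnault and Viehweg
for Koll\'ar's injectivity theorem \cite[Section 5]{EV}.

\begin{lem}\label{trace}
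Let $p>3(h+n)$. An element of $H^1(\Mb_{h,n,\F},K\otimes\lambda^N)$ all of
whose traces vanish is zero.
\end{lem}

\begin{proof}
For $h=0$ and $n\geqslant 4$ the group is dual to
$H^{n-4}(\Mb_{0,n},\cO)$. It vanishes unless $n=4$, and then the trace is
an isomorphism. The case $(0,3)$ is trivial, so let $h\geqslant 1$.

The bundle $\cA=\lambda^N(-D)$ on $\cB$ is ample. For $h=1$ it is
$\lambda^{N-12}$. For $h\geqslant 2$ we use that, in every characteristic,
$\lambda^{12}(-D)$ is ample \cite{Mu,Co} and $\lambda$ is semiample
\cite[Chapter V]{FC}. We denote pullbacks of $\cA$ by the same letter, so
that $K\otimes\lambda^N=K(\Delta)\otimes\cA$.

Take a large $r$, prime to $p$, such that $\cA^r$ descends to a very ample
bundle on the coarse space, and let $\Theta$ be a general member of
$|\cA^r|$ over $\F$. Partition each boundary stratum of $\cB$, including
the open one, by the order of the automorphism group. These orders are
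prime to $p$, so the pieces are smooth and unramified over the coarse
space. By Bertini's theorem $\Theta$ is transverse to all of them. The
strata of $Y$ map smoothly to those of $\cB$. Hence the pullback
$\Theta_Y$ is smooth and $\Delta_Y+\Theta_Y$ has normal crossings. Since
$r$ is large, $\Theta$ lifts to $W$.

Apply Theorem~\ref{hodge}(1) to the cyclic cover of $Y$ of degree $r$
branched along $\Theta_Y$. One eigenspace of the direct image of its
logarithmic de Rham complex is
$$\mathcal K^\bullet=\Omega_Y^\bullet(\log(\Delta_Y+\Theta_Y))
\otimes\cA^{1-r},$$
with residue $(r-1)/r$ along $\Theta_Y$. Its top term is
$K_Y(\Delta_Y)\otimes\cA$, and by degeneration $H^1$ of this sheaf injects
into the hypercohomology of $\mathcal K^\bullet$. The inclusion
$\mathcal K^\bullet\ra\mathcal K^\bullet(\Theta_Y)$ is a
quasi-isomorphism, since the residue $-1/r$ on the quotient is invertible.
Therefore
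$$H^1(Y,K_Y(\Delta_Y)\otimes\cA)\ra H^1(Y,K_Y(\Delta_Y)\otimes\cA^{r+1})$$
is injective. Taking $G$-invariants, we get the same statement on
$\Mb_{h,n}$. By Serre vanishing the target there is
$H^0(\cB,R^1\pi_*K(\Delta)\otimes\cA^{r+1})$. It follows that
$$H^1(\Mb_{h,n},K\otimes\lambda^N)\ra
H^0(\cB,R^1\pi_*K\otimes\lambda^N)$$
is injective.

As $R^1\pi_*K$ is locally free, it remains to consider the fibre of $\pi$
over a smooth curve $X$. This fibre is an iterated blow-up of $X^n$, or of
$X^{n-1}$ if $h=1$, along smooth centres. Such blow-ups do not change the
cohomology of the canonical bundle, and by the K\"unneth formula $H^1$ of
the canonical bundle of a power of $X$ is detected by the traces along the
factors.
\end{proof}

\section{Jacobi diagrams and logarithmic forms}

In this section we show that the values of a section of $\cL$ at certain
nodal curves are subject only to the residue theorem.

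Call a pair $(h,n)$ \emph{special} if $300\leqslant h\leqslant 2500$ and
$1\leqslant n\leqslant 300$. For these $h$ the bundle $\lambda$ is big on
$\Mb_h$ and the general curve has no automorphisms. We can therefore fix
an odd $N\geqslant 13$ such that, for every special pair, the bundle
$K\otimes\lambda^N\otimes E^{\otimes n}$ on $\Mb_{h,\Q}$ is generated at
the generic point by its global sections. The same then holds over $\F$
for all $p$ greater than an absolute constant $p_0\geqslant 23$. From now
on $p>p_0$.

For each special pair choose a curve over $\F$ at which this bundle is
generated. Since $n\leqslant h$, we can choose points $x_1,\dots,x_n$ on it
and regular $1$-forms $\alpha_1,\dots,\alpha_n$ such that
$\alpha_i(x_j)\ne0$ exactly when $i=j$. Lift the pointed curve to a pointed
curve $C_{h,n}$ over $W$, and choose a generator of the fibre of $\cL$ at
$C_{h,n}$. Extending $\alpha_1\otimes\cdots\otimes\alpha_n$ and using
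(\ref{push}), we obtain a section
\begin{equation}\label{eta}
\eta_{h,n}\in H^0(\Mb_{h,n,\F},\cL(-D))
\end{equation}
whose value is $1$ at $C_{h,n}$ and $0$ at every nontrivial renumbering of
$C_{h,n}$.

A \emph{diagram} of type $(g,k)$ is a connected stable graph of genus $g$
with $k$ numbered legs, each vertex of which is one of the following:
\begin{itemize}
\item[(I)] a trivalent vertex of genus $0$, with a cyclic order of its
half-edges;
\item[(II)] a \emph{special vertex}, whose genus and valence form a special
pair, with a linear order of its half-edges.
\end{itemize}
Let $J_{g,k}$ be the $\Z[1/2]$-module generated by these diagrams, with
two kinds of relations. The first says that reversing a cyclic order
changes the sign. The second is the \emph{sliding relation}. Suppose that a
graph is a diagram except for one loose half-edge $t$, and let $v$ be a
vertex. For each half-edge $j$ at $v$, attach $t$ to a new trivalent vertex
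on $j$, with the cyclic order (towards $v$, $t$, away from $v$). The
relation says that the resulting diagrams add up to zero. For a trivalent
$v$ it is the Jacobi identity.

If $t$ is attached in turn to all half-edges of a diagram, the two halves
of each edge cancel. Adding the sliding relations at all vertices thus
gives the following fact.
\begin{equation}\label{legs}
\text{The sum of the ways of attaching a new leg to a leg of a diagram is
zero.}
\end{equation}
We write $I_{g,k}\subset J_{g,k}$ for the span of the diagrams in which two
legs meet at a vertex of genus $0$.

A diagram $Q$ determines a stable curve over $W$, glued from the curves
$C_{h,n}$ and from three-pointed lines. By (L1) and (L2) it also determines
a generator of the fibre of $\cL$ at this curve. So a section $\omega$ of
$\cL_{g,k}$ over $W$ or $\F$ has a value $\omega(Q)$ in $W$ or $\F$.

\begin{lem}\label{evaluate}
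The function $Q\mapsto\omega(Q)$ defines a homomorphism on $J_{g,k}$. If
$\omega$ vanishes on $D_{\rt}$, this homomorphism vanishes on $I_{g,k}$.
\end{lem}

\begin{proof}
The sign relation follows from (L1). For the sliding relation, let the
point corresponding to $t$ move along the curve corresponding to $v$. By
(L2) and (L3), $\omega$ restricts to a section of $\omega_{\log}$ on that
curve. Up to a common sign its residues are the values of $\omega$ on the
terms of the relation, so these add up to zero. The last statement is
clear.
\end{proof}

\begin{thm}\label{extend}
Let $g\geqslant 2$ and $p>3(2g+k)$. For every homomorphism
$\ws:J_{g,k}\ra\F$ which vanishes on $I_{g,k}$ there is a section $\omega$
of $\cL(-D_{\rt})$ on $\Mb_{g,k,\F}$ such that $\omega(Q)=\ws(Q)$ for all
diagrams $Q$.
\end{thm}

\begin{proof}
For all stable pairs with $h\leqslant g$ and $2h+n\leqslant 2g+k$ we
construct $\Sigma_n$-invariant elements
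$$\Omega_{h,n}\in H^0(\Mb_{h,n,\F},\cL)\otimes J_{h,n}$$
with two properties.
\begin{itemize}
\item[(a)] The pullback of $\Omega_{h,n}$ under a gluing map is the product
of the elements $\Omega$ of the vertices, the diagrams being joined along
the edges.
\item[(b)] If $Q$ is a diagram with one vertex and no edges, then
$\Omega_{h,n}(Q)=Q$.
\end{itemize}
We use induction on $3h-3+n$. The element $\Omega_{0,3}$ is determined by
(b).

In the inductive step, (a) prescribes a section for each stable graph with
one edge. By (L2) and the inductive hypothesis, these sections are
invariant under the automorphisms of the graphs and agree on the strata
with two edges. Since $D$ has normal crossings, they define a
$\Sigma_n$-invariant element $\Omega^\partial$ of
$H^0(D,\cL)\otimes J_{h,n}$. The obstruction to extending it lies in
$$H^1(\Mb_{h,n,\F},\cL(-D))\otimes J_{h,n}
=H^1(\Mb_{h,n,\F},K\otimes\lambda^N)\otimes J_{h,n}.$$
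We compute its $i$-th trace over the open part $\M_{h,n-1}$. There $D$ is
the union of the $n-1$ sections of the universal curve, and the trace is
the sum of the residues of $\Omega^\partial$ along them. By (L3) and (a),
this sum is obtained up to sign from $\Omega_{h,n-1}$ by attaching the leg
$i$ to each of the other legs in turn. It vanishes by (\ref{legs}).
Lemma~\ref{trace} now shows that $\Omega^\partial$ extends. Averaging over
$\Sigma_n$ gives an invariant extension $\Omega'$.

If $(h,n)$ is not special, put $\Omega_{h,n}=\Omega'$. Otherwise let $Q$ be
the diagram corresponding to $C_{h,n}$ and put
$$\Omega_{h,n}=\Omega'+\sum_{\sigma\in\Sigma_n}
\sigma\bigl(\eta_{h,n}\otimes(Q-\Omega'(Q))\bigr).$$
By (\ref{eta}) this does not change the boundary values and it achieves
(b). This completes the induction.

Properties (a) and (b) imply that $\Omega_{g,k}(Q)=Q$ for every diagram, so
$\omega=\ws(\Omega_{g,k})$ has the required values. A diagram of genus $0$
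is a trivalent tree, and when one of its legs is taken as a root, two of
the other legs meet at a vertex. By (a), the restriction of $\Omega_{g,k}$
to $D_{\rt}$ therefore has coefficients in $I_{g,k}$. Hence $\omega$
vanishes on $D_{\rt}$.
\end{proof}

\section{An identity for invariant forms on Lie algebras}

Sliding a leg around a vertex gives a conservation law, as for a flow in a
graph. Such laws alone cannot produce torsion, since the incidence matrix
of an oriented graph is totally unimodular. In this section we find a
configuration which imposes an equation of a different kind.

Let $L$ be the free Lie algebra over $\Z[1/2]$ on $a,b_1,\dots,b_6$. Let
$M$ be the part of the coinvariants $(L^{\otimes5})_L$ which has degree one
in each $b_i$. It is graded by the degree in $a$. The substitutions
$b_i\mapsto[a,b_i]$ define commuting operators $s_1,\dots,s_6$ of degree
one on $M$. For $S\subset\{1,\dots,6\}$ put $s_S=\sum_{i\in S}s_i$. We give
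the six letters the weights
$$(w_1,\dots,w_6)=(1,1,3,3,-4,-4).$$
The nonempty proper subsets of total weight zero are those with exactly one
element from each of $\{1,2\}$, $\{3,4\}$ and $\{5,6\}$. Let $\delta$ be
the product of the $s_S$ over all subsets of nonzero weight.

For $x,y,z\in L$ define elements of $(L^{\otimes5})_L$ by
$$\Phi_x(y)=x\otimes x\otimes x\otimes x\otimes y,\qquad
\Psi_x(y,z)=(\partial_y\Phi)_x(z)-(\partial_z\Phi)_x(y),$$
where $\partial_y$ is the derivative with respect to $x$ in the direction
$y$. Put
$$A(i;j,l)=\frac{[b_l,[b_j,b_i]]}{s_i(s_i+s_j)}+
\frac{[b_j,[b_l,b_i]]}{s_i(s_i+s_l)},$$
and define two elements of $M[1/\delta]$ by
$$X'=\Psi_a(A(1;3,5),A(4;2,6)),\qquad X''=\Psi_a(A(1;3,6),A(4;2,5)).$$

\begin{lem}\label{identity}
There is a homogeneous element $X\in M$, whose image in $M[1/\delta]$ is
$\delta^jX'$ for some $j\geqslant0$, such that
$$s_6X=s_5X\qquad\text{and}\qquad(s_1+s_2+s_3+s_4)X=-2s_5X.$$
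\end{lem}

\begin{proof}
In the coinvariants one has
$(\partial_{[\xi,x]}\Phi)_x(y)+\Phi_x([\xi,y])=0$ for all $\xi\in L$.
Taking $\xi=x$ gives $\Phi_x([x,y])=0$, and differentiating this gives
$(\partial_z\Phi)_x([x,y])=\Phi_x([y,z])$. The first relation also gives
$(\partial_{[x,y]}\Phi)_x(z)=\Phi_x([y,z])$. Hence
$$\Psi_x([x,y],z)=0.$$
Put $x=a+\sum t_ib_i$ and let $\Psi_S$ be the coefficient of
$\prod_{i\in S}t_i$ in $\Psi_x$. Suppose that $y$ and $z$ are Lie monomials
in the $b_i$ with $i\in S'$ and $i\in S''$ respectively, where $S,S',S''$
partition $\{1,\dots,6\}$. Then the last identity says
\begin{equation}\label{rec}
s_{S'}\Psi_S(y,z)=-\sum_{i\in S}\Psi_{S-\{i\}}([b_i,y],z).
\end{equation}
By antisymmetry there is a similar formula in the second argument.

Since $\Psi_x$ is cubic in $x$, we have $\Psi_{\{2,3,5,6\}}(b_1,b_4)=0$.
Expand this element in $M[1/\delta]$ by applying (\ref{rec}) as long as
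$S'$ has nonzero weight. The terms which reach $S=\emptyset$ have
$S'=\{1,2,3,5,6\}$ and vanish by (\ref{rec}). The others stop at
$S'=\{1,3,5\}$ or $S'=\{1,3,6\}$. We obtain
$$\Psi_{\{2,6\}}(A(1;3,5),b_4)+\Psi_{\{2,5\}}(A(1;3,6),b_4)=0.$$
Two steps of the recursion in the second argument turn this into
$X'+X''=0$.

By the case $S=\emptyset$ of the two recursions, $X'$ is killed by
$s_1+s_3+s_5$ and $s_2+s_4+s_6$, and $X''$ is killed by $s_1+s_3+s_6$. So
$X'$ is killed by all three forms, and therefore satisfies the two stated
equations. For large $j$ the element $\delta^jX'$ has a homogeneous
preimage in $M$ which satisfies them too.
\end{proof}

We fix such an $X$. It does not depend on $p$. We next construct a Lie
algebra over $\F$ which detects it.

Let $U_1,U_2,U_3$ be vector spaces with bases $(e_1,e_2)$, $(e_3,e_4)$ and
$(e_5,e_6)$. Let $T=(\F\oplus U_1)\otimes(\F\oplus U_2)$ be the commutative
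algebra with $U_1^2=U_2^2=0$, and put
$$\fn=(U_1\oplus U_2)\ltimes(T\otimes U_3).$$
Here both factors are abelian and the first acts on the second by
multiplication. Giving $e_i$ the weight $w_i$ defines a grading of $T$ and
$\fn$, and we let $\partial$ be the derivation which multiplies by the
weight. The ideal $[\fn,\fn]$ is abelian of dimension $16$, with weights
$-3$, $-1$ and $0$. The weight zero part of $\fn$ is
$$\fz=U_1\otimes U_2\otimes U_3,$$
and it is central. For $\sigma\in\F_p^*$ let $\fh_\sigma=\F a\ltimes\fn$,
where $a$ acts by $\sigma\partial$. We map $L$ to $\fh_\sigma$ by
$a\mapsto a$ and $b_i\mapsto e_i$. An invariant $5$-linear form on
$\fh_\sigma$ then gives a linear function on $M$.

\begin{lem}\label{detect}
There is an invariant $5$-linear form $F_\sigma$ on $\fh_\sigma$ such that
$F_\sigma(X)\ne0$.
\end{lem}

\begin{proof}
Write $x\in\fh_\sigma$ as $x=\ell a+u_1+u_2+\mu$, with $u_i\in U_i$ and
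$\mu\in T\otimes U_3$. Where $\ell\ne0$, put
$$\xi_1=\frac{u_1}{\sigma\ell},\qquad\xi_2=\frac{u_2}{3\sigma\ell},\qquad
\varepsilon=(1+\xi_1)(1+\xi_2)\in T,$$
and let $P(x)$ be the component of $\varepsilon\mu$ in $\fz$. We claim that
$P$ is invariant. Consider the derivative of $\varepsilon\mu$ in the
direction $[y,x]$. If $y\in U_i$, then $\xi_i$ changes by $-y$ and $\mu$
changes by $y\mu$, so the derivative is zero. If $y\in T\otimes U_3$, it is
$$-\varepsilon(\sigma\ell\partial+u_1+u_2)y=-\sigma\ell\,
\partial(\varepsilon y).$$
If $y=a$, it is $\sigma\partial(\varepsilon\mu)$. None of these has a
component of weight zero, which proves the claim.

Let $\beta=\det\otimes\det\otimes\det$, an alternating form on $\fz$. Then
$$\phi=\ell^3\beta(P,dP)$$
is an invariant rational $1$-form whose coefficients are homogeneous of
degree $4$. We show that it is polynomial. The function $P$ is a sum of
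terms $c\,\alpha_1\otimes\alpha_2\otimes e_j$, where $c$ is a coordinate of
$\mu$ and each $\alpha_i$ is either $\xi_i$ or a basis vector of $U_i$.
Expand $\beta(P,dP)$ by the Leibniz rule. Each term is a polynomial
multiplied by a determinant on $U_1$ and a determinant on $U_2$, and $d$
enters at most one of the two determinants. A determinant without $d$ has a
pole of order at most $1$ along $\ell=0$, because $\det(\xi_i,\xi_i)=0$. A
determinant with $d$ has a pole of order at most $2$, because
$\det(\xi_i,d\xi_i)$ is a constant multiple of $\det(u_i,du_i)/\ell^2$. So
the total order is at most $3$.

Let $F_\sigma$ be the form, symmetric in its first four arguments, with
$F_\sigma(x,x,x,x,y)=\phi_x(y)$. It satisfies
$F_\sigma(s_iY)=\sigma w_iF_\sigma(Y)$ for $Y\in M$, so it extends to
$M[1/\delta]$. For $y,z\in\fz$ we have
$F_\sigma(\Psi_a(y,z))=2\beta(y,z)$. With $s_i=\sigma w_i$, the elements
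$A(1;3,5)$ and $A(4;2,6)$ become
$$\frac{e_1\otimes e_3\otimes e_5}{3\sigma^2}\qquad\text{and}\qquad
\frac{e_2\otimes e_4\otimes e_6}{3\sigma^2}.$$
Hence $F_\sigma(X')=2/(9\sigma^4)\ne0$, and so $F_\sigma(X)\ne0$.
\end{proof}

\section{Jacobi diagrams of prime order}

By Lemma~\ref{identity}, a copy of $X$ supplies three quantities of the
form $t$, $t$ and $-2t$. We begin by encoding $p$ in a system of equations
built from such triples.

\begin{lem}\label{system}
Let $m=\lfloor\log_2p\rfloor$ and let $\nu\geqslant 6m+2$ be even. There is
a system of equations in $\nu$ unknowns, each equation stating that a sum
of two or three terms is zero, with the following properties.
\begin{itemize}
\item[(1)] The terms of the system are $t$, $t$ and $-2t$ for each unknown
$t$.
\item[(2)] The incidence graph of unknowns and equations is connected.
\item[(3)] There is a solution in $\F_p$ in which no unknown is zero.
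\item[(4)] For some unknown $t$, the equation $2pt=0$ is an integral
combination of the equations.
\end{itemize}
\end{lem}

\begin{proof}
Write $p=\sum_{i=0}^m\epsilon_i2^{m-i}$ with $\epsilon_i\in\{0,1\}$, so
that $\epsilon_0=\epsilon_m=1$. Put $r=\nu/2-m-1\geqslant 2m$. Take unknowns
$x_0,\dots,x_{m-1},y_0,\dots,y_r$ and the equations
\begin{align*}
y_j+y_{j+1}&=0\qquad(0\leqslant j<r),\\
x_i-2x_{i-1}-2\epsilon_iy_{2i}&=0\qquad(0\leqslant i\leqslant m),
\end{align*}
where $x_{-1}=x_m=0$ and zero terms are omitted. They imply $2py_0=0$ over
$\Z$. Modulo $p$ they have the solution $y_j=(-1)^j$,
$x_i=2\lfloor p/2^{m-i}\rfloor$, in which no unknown vanishes. Each unknown
$t$ occurs at most twice as $t$ and at most once as $-2t$.

Now add a second copy of the system, in unknowns $t'$, and extend the
solution by $t'=-t$. For each unused term $t$ add the equation $t+t'=0$, and
for each unused term $-2t$ add the equation $-2t-2t'=0$. The result is
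connected, since $x_0$ has an unused term.
\end{proof}

\begin{thm}\label{diagram}
There is a constant $C_1$ with the following property. If
$C_1g<p\leqslant 2^{g/10^4}$, then for some $k\leqslant C_1g$ there are an
element $Z\in J_{g,k}$ and a homomorphism $\ws:J_{g,k}\ra\F$ such that
$$pZ\in I_{g,k},\qquad\ws(I_{g,k})=0,\qquad\ws(Z)\ne0.$$
\end{thm}

\begin{proof}
We divide the proof into five steps.

\smallskip\noindent\emph{Step 1. The graph.}
Apply Lemma~\ref{system} with $\nu=2\lfloor g/2500\rfloor\geqslant 8m$.
Denote the unknowns by $t_v$, the equations by $f$, the solution in (3) by
$(\sigma_v)$ and the unknown in (4) by $t_{v_0}$. Let $\cG$ be the bipartite
graph whose vertices are the unknowns and the equations, with six edges
$(v,1),\dots,(v,6)$ at each $v$. The edges $(v,5)$ and $(v,6)$ end at the
equations containing the two terms $t_v$. The other four end at the
equation containing $-2t_v$.

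An equation $f$ has degree $d_f$ between $2$ and $12$. The graph $\cG$ is
connected, has between $\nu$ and $4\nu$ vertices, and has first Betti number
at most $6\nu$. Since $1206\nu\leqslant g\leqslant 2500\nu$, we can give the
vertices genera between $300$ and $2500$ so that the total genus is $g$.

\smallskip\noindent\emph{Step 2. The element $Z$.}
Replace each equation $f$ by a special vertex of the chosen genus and of
valence $24d_f+1$. Its first half-edge is a leg, called the \emph{mark} of
$f$. The others form $d_f$ blocks of $24$, one for each edge of $\cG$ at
$f$. The first $23$ half-edges of a block are legs, and the last one is
reserved for that edge.

Take a copy $M_v$ of $M$ for each $v$, with operators $s_{v,i}$. A generator
of $M_v$ is a list of five rooted binary trees with leaves labelled
$a,b_1,\dots,b_6$. Attach the five roots to a special vertex of valence $5$
and of the genus chosen for $v$. Join the leaf $b_i$ to the half-edge
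reserved for $(v,i)$, and make the leaves $a$ into legs. Doing this for all
$v$ produces a diagram of genus $g$. Legs other than marks will be called
\emph{ordinary}. Give the marks fixed numbers and sum over all numberings
of the ordinary legs. The sign and sliding relations show that this defines
a linear map $\gamma$ from each homogeneous part of $\bigotimes_vM_v$ to
some $J_{g,k}$. Put
$$Y=\bigotimes_vX,\qquad Z=\gamma(s_{v_0,5}Y).$$
Since $X$ is fixed, the number $k$ of legs of $Z$ is at most $C_1g$ for an
absolute constant $C_1$, which we take larger than $p_0$.

Slide an additional ordinary leg around the vertex $f$ in $\gamma(Y)$. The
terms in which it is attached to a leg lie in $I_{g,k}$. The term in which
it is attached to the edge $(v,i)$ is $-\gamma(s_{v,i}Y)$. Hence
$$\sum_{(v,i)\text{ at }f}\gamma(s_{v,i}Y)\in I_{g,k}.$$
By Lemma~\ref{identity}, this says that the elements $t_v=\gamma(s_{v,5}Y)$
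satisfy the equation $f$ in $J_{g,k}/I_{g,k}$. Property (4) gives
$pZ\in I_{g,k}$.

\smallskip\noindent\emph{Step 3. A Lie algebra and its tensors.}
Take a copy $\fn_v\supset\fz_v$ of $\fn\supset\fz$ for each $v$, with
generators $e_{v,i}$, and a central element $z_f$ for each $f$. Put
$$\fh=\Bigl(\F a\ltimes\bigoplus_v\fn_v\Bigr)\oplus\bigoplus_f\F z_f,
\qquad\fg=\fh\ltimes\fh^*,$$
where $a$ acts on $\fn_v$ by $\sigma_v\partial$ and $\fh^*$ is an abelian
ideal with the coadjoint action. The natural pairing is a nondegenerate
invariant symmetric form $\langle\,,\rangle$ on $\fg$. Let $\ell$ and
$z_f^*$ be the coefficients of $a$ and $z_f$; they are invariant linear forms
on $\fg$. Let $F_v$ be the pullback of the form of Lemma~\ref{detect} under
the quotient map $\fg\ra\fh_{\sigma_v}$. It is $\fg$-invariant.

To define a tensor for each equation, consider
$$\fj_v=[\fn_v,\fn_v]\oplus
\bigl(\fh_{\sigma_v}/[\fn_v,\fn_v]\bigr)^*\subset\fh\oplus\fh^*.$$
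This is an ideal of $\fg$, because $[\fn_v,\fn_v]$ is abelian and commutes
with the other $\fn_{v'}$ and with the $z_f$. It has dimension $23$, and its
weights belong to $\{-3,-1,0,4\}$. For $x\in\fg$ put
$$\chi_v(x)=\prod_w\bigl(\ad x-w\sigma_v\ell(x)\bigr),\qquad
\theta_{v,i}(x)=\chi_v(x)e_{v,i},$$
where $w$ runs through the weights of $\fj_v$ with multiplicity. The ideal
$\ker\ell$ acts nilpotently on $\fg$, so $\chi_v(x)$ kills $\fj_v$ by the
Cayley--Hamilton theorem. None of $1,3,-4$ is a weight of $\fj_v$, so
\begin{equation}\label{output}
\theta_{v,i}(a)\text{ is a nonzero multiple of }e_{v,i}.
\end{equation}

We claim that for $y\in\fg$
\begin{equation}\label{semi}
[y,e_{v,i}]\equiv w_i\sigma_v\ell(y)e_{v,i}\pmod{\fj_v},
\end{equation}
provided that $i\geqslant 5$ or $\langle y,\fz_v\rangle=0$. This is clear for
$y\in\fh$. For $y\in\fh^*$ the left side is the linear form
$\pm y([e_{v,i},\cdot\,])$, and we need it to vanish on $[\fn_v,\fn_v]$. It
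does, since $[e_{v,i},[\fn_v,\fn_v]]$ lies in $\fz_v$ and is zero for
$i\geqslant 5$.

The derivative of $\chi_v(x)$ in the direction $[y,x]$ is
$[\ad y,\chi_v(x)]$. So whenever (\ref{semi}) holds, the derivative of
$\theta_{v,i}(x)$ in that direction is
$$[y,\theta_{v,i}(x)]-w_i\sigma_v\ell(y)\theta_{v,i}(x).$$
Let $F_{v,i}$ be the $24$-linear form obtained by polarizing
$\langle\theta_{v,i}(x),x'\rangle$ in $x$. We have just shown that, under
the same proviso, $y\cdot F_{v,i}=w_i\sigma_v\ell(y)F_{v,i}$. Define
$$F_f=z_f^*\otimes\bigotimes_{(v,i)\text{ at }f}F_{v,i}.$$
The sum of the numbers $w_i\sigma_v$ over the edges at $f$ is $-4$ times the
left side of the equation $f$ at the solution $(\sigma_v)$, so it is zero.
Let $\fz_f$ be the sum of the $\fz_v$ for which $-2t_v$ is a term of $f$. We
conclude that
\begin{equation}\label{partial}
y\cdot F_f=0\qquad\text{whenever }\langle y,\fz_f\rangle=0.
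\end{equation}

\smallskip\noindent\emph{Step 4. The homomorphism $\ws$.}
Let $Q$ be a diagram of type $(g,k)$. A \emph{labelling} of $Q$ is a
bijection from its special vertices to those of Step 2 which preserves genus
and valence. Given a labelling, place the tensors $F_v$ and $F_f$ at the
special vertices and $\langle[\cdot,\cdot],\cdot\rangle$ at the vertices of
genus $0$. Insert $z_f$ in the leg which bears the number of the mark of $f$,
insert $a$ in all other legs, and contract along the edges by means of
$\langle\,,\rangle$. Let $\ws(Q)$ be the sum of the results over all
labellings.

The sign relation holds, and so does the sliding relation at any vertex
carrying an invariant tensor. The tensor $F_f$ need not be invariant, and the
sliding relation at its vertex requires an argument. Contracting everything
except that vertex gives a tensor
$$R=\sum y\otimes R'\in\fg\otimes\fg^{\otimes(24d_f+1)},$$
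whose first factor belongs to the loose half-edge. We must show that
$\sum(y\cdot F_f)(R')=0$.

Choose a basis $(\kappa_\alpha)$ of $\fz_f$. Let $\tau_\alpha\in\fh^*$ be the
dual forms, extended by zero on $a$, on the $z_{f'}$, on the other $\fz_v$
and on the nonzero weight spaces. Each $\tau_\alpha$ commutes with $a$, with
the $z_{f'}$ and with $\fz_f$. Each term $-2t_v$ occurs in only one equation,
so $\tau_\alpha$ also preserves $F_{f'}$ for $f'\ne f$, by (\ref{partial}).
Thus $\tau_\alpha$ preserves every tensor which enters into $R$, and it
annihilates
$$R_\alpha=\sum\langle y,\kappa_\alpha\rangle R'.$$
Using (\ref{partial}) once more, we get
$$\sum(y\cdot F_f)(R')=\sum_\alpha(\tau_\alpha\cdot F_f)(R_\alpha)
=-\sum_\alpha F_f(\tau_\alpha\cdot R_\alpha)=0.$$
Hence $\ws$ is defined on $J_{g,k}$. It vanishes on $I_{g,k}$, because $a$ and
the $z_f$ commute with one another.

\smallskip\noindent\emph{Step 5. The value $\ws(Z)$.}
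Consider a labelling of a diagram occurring in $Z$ whose contribution is not
zero. The vertices $f$ have valence greater than $5$, and their marks force
each of them to carry its own tensor $F_f$. By (\ref{output}), the edge
$(v,i)$ then feeds a fixed nonzero multiple of $e_{v,i}$ into the leaf $b_i$.
For $v'\ne v$ the form $F_{v'}$ vanishes as soon as one argument lies in
$\fn_v$, so the vertex $v$ must carry $F_v$. The number of numberings of the
ordinary legs is prime to $p$, since $k<p$. Therefore $\ws(Z)$ is a nonzero
multiple of
$$-4\sigma_{v_0}\prod_vF_{\sigma_v}(X),$$
which is not zero by Lemma~\ref{detect}.
\end{proof}

\section{Large torsion primes for mapping class groups}

We can now prove the main result.

\begin{thm}\label{main}
There is a constant $C$ with the following property. Let $p$ be a prime with
$Cg<p\leqslant 2^{g/10^4}$. Then $H^*(\Ga_g,H^{\otimes j})$ has an element of
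order $p$ for some $j\leqslant Cg$. Moreover, for every $n\geqslant Cg$ each
of the groups
$$H^*(\Ga_g,H^{\otimes n}\oplus H^{\otimes(n+1)}),\qquad
H^*(\Pi_g^n,\Z),\qquad H^*(\M_{g,n}^{\rt},\Z)$$
has an element of order $p$.
\end{thm}

\begin{proof}
Put $C=3(C_1+N+2)$ and take $k$, $Z$ and $\ws$ from Theorem~\ref{diagram}. By
Theorem~\ref{extend} there is a section $\omega$ of
$$\cL(-D_{\rt})\cong K(\Delta)\otimes\lambda^N$$
on $\Mb_{g,k,\F}$ with $\omega(Z)\ne0$. Suppose that it lifts to a section
$\widetilde\omega$ of the same bundle over $W$. Since $pZ\in I_{g,k}$,
Lemma~\ref{evaluate} gives $p\,\widetilde\omega(Z)=0$ in $W$. Then
$\widetilde\omega(Z)=0$, and so $\omega(Z)=0$, a contradiction. Hence $\omega$
does not lift.

By (\ref{push}), we may regard $\omega$ as a section of
$K(D)\otimes\lambda^N\otimes E^{\otimes k}$ on $\Mb_g$ which does not lift. Put
$n_0=k+Ng$. Since $p>g$, the bundle $\lambda^N\otimes E^{\otimes k}$ is a
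direct summand of $E^{\otimes n_0}$ over $W$. Using (\ref{push}) again, we
obtain a section of $K(\Delta)$ on $\Mb_{g,n_0,\F}$ which does not lift. By
Lemma~\ref{betti}, the group $H^*(\M_{g,n_0}^{\rt},\Z)$ has an element of order
$p$.

For any $n$, the stack $\M_{g,n}^{\rt}$ is the Fulton--MacPherson configuration
space of the universal curve over $\M_g$ \cite{FM}. By the formulas for
blow-ups and projective bundles, its cohomology is a direct sum of shifted
copies of the groups $H^*(\mathcal C_g^i,\Z)=H^*(\Pi_g^i,\Z)$ with
$i\leqslant n$, and $i=n$ occurs. Since $p\nmid 2g-2$, the Euler class of the
fibres of $\rho:\mathcal C_g\ra\M_g$ gives a splitting
$$R\rho_*\Z_{(p)}\cong\Z_{(p)}\oplus H_{(p)}[-1]\oplus\Z_{(p)}[-2].$$
By the K\"unneth formula, $H^*(\Pi_g^i,\Z_{(p)})$ is a direct sum of shifted
copies of the groups $H^*(\Ga_g,H_{(p)}^{\otimes j})$ with $j\leqslant i$, and
every such $j$ occurs.

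It follows that $H^*(\Ga_g,H^{\otimes j})$ has an element of order $p$ for some
$j\leqslant n_0\leqslant Cg$. The same decompositions then give the statements
on $\Pi_g^n$ and $\M_{g,n}^{\rt}$ for all $n\geqslant Cg$. Finally, $p\nmid 2g$,
so the intersection form makes $H_{(p)}^{\otimes j}$ a direct summand of
$H_{(p)}^{\otimes(j+2)}$. This gives the remaining statement.
\end{proof}

\begin{cor}\label{pure}
Let $p$ and $n$ be as in Theorem~\ref{main}, and let $0\leqslant m\leqslant p-2g$.
Then $H^*(P\Ga_g^m,H^{\otimes n}\oplus H^{\otimes(n+1)})$ has an element of
order $p$.
\end{cor}

\begin{proof}
For $0\leqslant i<m$, the fibre of $BP\Ga_g^{i+1}\ra BP\Ga_g^i$ is homotopy
equivalent to a finite complex of Euler characteristic $2-2g-i$, which is prime
to $p$. By the Becker--Gottlieb transfer \cite{BG}, the induced map on
$p$-local cohomology is split injective for any coefficients coming from
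$\Ga_g$.
\end{proof}

\begin{cor}\label{exponent}
For large $g$ and $n\geqslant Cg$, the torsion subgroup of each of the three
groups displayed in Theorem~\ref{main} has exponent at least
$\exp(2^{g/10^4-1})$.
\end{cor}

\begin{proof}
The exponent is divisible by all primes between $Cg$ and $2^{g/10^4}$, and the
prime number theorem estimates their product.
\end{proof}

\begin{rem}
The groups $\Ga_g$, $P\Ga_g^m$ and $\Pi_g^n$ have torsion free subgroups of
index $|{\rm Sp}_{2g}(\F_3)|<3^{2g^2+g}$, and this number annihilates their
Farrell cohomology with any coefficients. For $m>2g+2$ the group $P\Ga_g^m$ is
torsion free and its Farrell cohomology is zero. So the classes found here are
invisible to Farrell cohomology, and those of $\Ga_g$ lie in degrees at most
$4g-5$. Since $p$ divides the order of no automorphism group, the torsion of
$\mathcal C_g^n$ and $\M_{g,n}^{\rt}$ is also present in the cohomology of their
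coarse moduli spaces.
\end{rem}

\begin{rem}
The proof does not apply to $H^*(\Ga_g,\Z)$ or $H^*(P\Ga_g^n,\Z)$. The
coefficients are needed to absorb the twist by $\lambda^N$, on which
Lemma~\ref{trace} depends. Logarithmic forms on $\M_{g,n}$ may have poles along
$D_{\rt}$, and then they need not vanish on $I_{g,n}$. We leave open whether
these groups have exponentially large torsion primes.
\end{rem}

\end{document}
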